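\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}{Problem}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\HH{{\mathbb H}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\fg{{\mathfrak g}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Sym}{Sym}
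\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Boundedness of sections of flag bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple algebraic group, and $X$ a complex projective variety of Picard number one whose dimension is at least the Coxeter number of $G$. We prove that the sections of any $G/P$-bundle over $X$ form a bounded family. In particular, the subbundles of a vector bundle on $X$ are bounded if and only if its rank is at most $\dim X$. This follows from an inequality of Arakelov type, valid over every projective variety, whose exponent is optimal for all ordinary and Lagrangian Grassmannians.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In 1974 Tango proved that every morphism from $\P^n$ to a Grassmannian of subspaces of $\C^N$ is constant when $n\geq N$ \cite{Ta}. Statements of this kind lie behind many splitting theorems for uniform bundles. While extending those theorems to principal bundles, Mu\~noz, Occhetta and Sol\'a Conde found that the role of $N$ is played, for a simple group $G$, by its Coxeter number $h$. For $G$ of classical type, they showed that a projective manifold $X$ has only constant maps to the varieties $G/P$ as soon as its effective good divisibility is at least $h$, with an extra condition in type ${\rm D}$ \cite[Section~4]{MOS}. This invariant was later computed for homogeneous $X$ in \cite{NO,MOS2,HLL}. All these arguments take place in the cohomology ring of $X$, and they require it to have no effective zero divisors of low degree.

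For an arbitrary $X$ of large dimension nonconstant maps to $G/P$ may exist, and one asks instead whether their degree is bounded. This question has been studied mainly for maps between varieties of the same dimension; see \cite{La,PaS,HM,Am,KT}. Since a map to $G/P$ is a section of a trivial bundle, its natural setting is the following.

\begin{problem}\label{prob:main}
{\it When do the sections of a $G/P$-bundle over a projective variety form a bounded family?}
\end{problem}

We show that the Coxeter number governs this problem too, and that the cohomological hypothesis on $X$ can be replaced by one on its dimension.

\begin{theorem}\label{thm:bounded}
Let $G$ be a simple algebraic group with Coxeter number $h$, and $P\subset G$ a parabolic subgroup. Let $X$ be a complex projective variety of Picard number one, possibly singular, with $\dim X\geq h$. Then the scheme of sections of any $G/P$-bundle over $X$ is of finite type. In particular, so is $\Hom(X,G/P)$.
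\end{theorem}

Note that $h$ grows linearly with the rank of $G$, while $\dim G/P$ may grow quadratically. For vector bundles we obtain a complete answer to Problem \ref{prob:main}.

\begin{corollary}\label{cor:vector}
Let $X$ be a complex projective variety of Picard number one.
\begin{enumerate}
\item The subbundles of a vector bundle $\cV$ on $X$ form a bounded family if and only if $\rk\cV\leq\dim X$.
\item The vector bundles on $X$ generated by $N$ global sections form a bounded family if and only if $N\leq \dim X$.
\end{enumerate}
\end{corollary}

For instance, the regular distributions on a projective manifold of Picard number one always form a bounded family. Theorem \ref{thm:bounded} is a consequence of the next inequality, which is our main result and needs no assumption on the base.

\begin{theorem}\label{thm:main}
Let $G$ be simple, $P\subset G$ a maximal parabolic subgroup, and $e=h$. If $G/P$ is the Lagrangian Grassmannian $\LG(l,2l)$, one may also take $e=l+1$. Let $\pi:Y\to X$ be a $G/P$-bundle over a complex projective variety of dimension $n\geq e$, and let $H$ and $A$ be ample divisors on $Y$ and $X$. Then there is a constant $C$ such that every section $\sigma$ of $\pi$ satisfies
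\begin{equation}\label{eq:main}
(\sigma^*H)^{e}\cdot A^{n-e}\ \leq\ C\,(\sigma^*H)^{e-1}\cdot A^{n-e+1}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:endo}
Let $G/P$ and $e$ be as in Theorem \ref{thm:main}. Let $X$ be a projective toric variety, an abelian variety or, more generally, a projective variety with a polarized endomorphism. Then the image of every morphism $X\to G/P$ has dimension smaller than $e$.
\end{corollary}

Thus Tango's theorem extends to all these varieties, whatever their cohomology. Already for $X=\P^n$, the corollary shows that a nonconstant map to $\LG(l,2l)$ requires $n\leq l$, where \cite{MOS} gives $n\leq 2l-1$.

For $\P^{h-1}$-bundles, (\ref{eq:main}) follows from the relation defining the Chern classes. In general it is not a formal property of cohomology classes, and it fails in positive characteristic (Remark \ref{rem:frobenius}). We prove it by applying Saito's vanishing theorem to the intersection cohomology Hodge module of a Schubert divisor. The Coxeter number enters through the characteristic variety of this module, whose image under the moment map has dimension $h-1$; this is a consequence of known results on highest weight modules. The descending induction that we use is modelled on the proofs of Arakelov inequalities in \cite{Ko,VZ} and on Manivel's vanishing theorems \cite{Ma}. The idea of playing Hodge theory against the size of a characteristic variety was used on abelian varieties by Popa and Schnell \cite{PoS}.

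Section \ref{sec:prelim} contains a transversality lemma and the facts on Hodge modules that we need. The modules attached to Schubert divisors are studied in Section \ref{sec:schubert}. Section \ref{sec:estimate} gives the cohomological estimate from which, in Section \ref{sec:main}, we deduce the statements above. In the last section we discuss their sharpness and apply them to uniform flag bundles.

\section{Setup and preliminaries}\label{sec:prelim}

We work over $\C$, and varieties are irreducible. Sections are always morphisms, and subbundles have locally free quotient. We write $\Gr(r,N)$ for the Grassmannian of $r$-dimensional subspaces of $\C^N$.

\subsection{Flag bundles}\label{ssec:flag}
Fix a simple group $G$ with Lie algebra $\fg$, a Borel subgroup $B$, and a parabolic subgroup $P\supset B$. Set $F:=G/P$. An {\it $F$-bundle} over $X$ is a morphism $\pi:Y=E\times^GF\to X$, where $E\to X$ is a principal $G$-bundle. Unless otherwise stated $P$ is maximal. Then the complement of the open $B$-orbit in $F$ is the {\it Schubert divisor} $\Delta_F$. It is the ample generator of $\Pic(F)$, and it has rational singularities \cite{Ra}.

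Suppose that $X$ is smooth, and that a reduction of $E$ to $B$ has been chosen. Then $\pi$ is Zariski locally trivial, with transition functions in $B$. The $B$-orbits of $F$ define smooth locally closed subvarieties of $Y$, that we call {\it cells}, and $\Delta_F$ defines a $\pi$-ample divisor $\Delta\subset Y$. A section of $\pi$ is called {\it transversal} if it is transversal to all the cells.

\begin{lemma}\label{lem:transversal}
Let $X$ be smooth and projective, of positive dimension, and let $\Sigma$ be a countable set of sections of an $F$-bundle over $X$. After base change by a generically finite morphism from a smooth projective variety onto $X$, there is a reduction to $B$ such that, for all $\sigma\in\Sigma$, the section $\sigma$ is transversal and $\sigma^*\cO_Y(\Delta)$ is the square of a line bundle.
\end{lemma}

\begin{proof}
The pullback of $E$ to $Z:=E/B$ has a tautological reduction to $B$. The cells of $Z\times_XY=E\times^G(G/B\times F)$ correspond to the $G$-orbits of $G/B\times F$, so each of them is smooth over $Y$. The section $\sigma_Z:Z\to Z\times_XY$ induced by $\sigma$ maps the fibers of $Z\to X$ isomorphically onto fibers of $Z\times_XY\to Y$. Hence $\sigma_Z$ is transversal.

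The inverse images of the cells by the $\sigma_Z$, $\sigma\in\Sigma$, are countably many smooth locally closed subsets of $Z$. By Bertini's theorem, a very general complete intersection $X'\subset Z$ of very ample divisors, with $\dim X'=\dim X$, is smooth, irreducible and transversal to all of them. It surjects onto $X$, and the sections induced over $X'$ are transversal.

To obtain square roots we use the coverings of Bloch and Gieseker \cite{BG}. The group $\Pic(X')/2\Pic(X')$ is generated by finitely many very ample classes. Given one of them, with associated map $X'\to \P^N$, we replace $X'$ by a component of $X'\times_{\P^N}\P^N$, where $\P^N\to\P^N$ is the map squaring the coordinates, followed by a very general projectivity. The given class becomes a square. By Kleiman's transversality theorem the new base is smooth, and the inverse images of our countably many subsets are smooth of the same codimension, so the sections remain transversal. We repeat this with the pullbacks of the other generators.
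\end{proof}

\subsection{Hodge modules}\label{ssec:hodge}
By a Hodge module on a smooth variety $Y$ we mean a polarizable Hodge module in the sense of Saito \cite{Sa1,Sa2}. We only use its underlying filtered left $\cD_Y$-module $\cN$, and we allow ourselves to shift the indices of the filtration. The graded sheaf $\gr\cN$ is a coherent $\Sym T_Y$-module. Its support in $T^*Y$ is the characteristic variety $\Ch(\cN)$, which is conic and Lagrangian. We need three facts.

\smallskip
\noindent{\bf (H1)} Every reduced hypersurface $D\subset Y$ has an intersection cohomology Hodge module $\IC_D$, whose formation commutes with smooth pullback. The lowest nonzero piece of its filtration is $\omega_Y^{-1}\otimes\nu_*\omega_{D'}$, where $\nu:D'\to D$ is a resolution \cite{Sa3}. If $D$ has rational singularities, this is $\cO_D(D)$.

\smallskip
\noindent{\bf (H2)} Let $f:X\to Y$ be a morphism of smooth varieties. Assume that $L_if^*\gr\cN=0$ for $i>0$, and that no nonzero covector of $\Ch(\cN)$ pulls back to zero on $X$. Then $f^*\cN$ underlies a Hodge module with $\gr f^*\cN=f^*\gr\cN$, where $T_X$ acts through $df$. This is the theorem on non-characteristic pullback; see \cite[Sections 8--9]{Sc}.

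\smallskip
\noindent{\bf (H3)} Let $\cN$ be a Hodge module on a smooth projective variety $X$ of dimension $n$. The action of $T_X$ defines complexes, that we place in degrees $0,\dots,n$:
$$
\DR_j(\cN):=\big[\gr_j\cN\to\Omega^1_X\otimes\gr_{j+1}\cN\to\dots\to\Omega^n_X\otimes\gr_{j+n}\cN\big].
$$
If $M$ is an ample line bundle, then $\HH^i(X,\DR_j(\cN)\otimes M^{-1})=0$ for all $j$ and all $i<n$ \cite[Proposition 2.33]{Sa2}.

\section{Hodge modules associated with Schubert divisors}\label{sec:schubert}

Let $\mu:T^*F\to\fg^*$ be the moment map, dual to the infinitesimal action of $\fg$ on $F$. Since $F$ is homogeneous, $\mu^{-1}(0)$ is the zero section.

\subsection{The Coxeter number}
Set $\cG_F:=\gr\IC_{\Delta_F}$, graded so that it starts in degree zero.

\begin{proposition}\label{prop:coxeter}
The cone $\mu(\Supp\cG_F)\subset\fg^*$ has dimension $h-1$.
\end{proposition}

\begin{proof}
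Let $W$ be the Weyl group, $w_0$ its longest element, $l$ the rank of $G$, $R=lh/2$ the number of positive roots, and $\rho$ their half sum. Pulling back to $G/B$ does not change the image of the characteristic variety in $\fg^*$. It replaces $\Delta_F$ by the Schubert variety $X_w$, where $w=w_0s$ and $s$ is a simple reflection.

The global sections of the intersection cohomology $\cD$-module of $X_w$ form the simple module of highest weight $-w\rho-\rho$ \cite{BB,BK}. The image by $\mu$ of the characteristic variety is the associated variety of this module \cite[Section 1]{BoBr}. Its dimension, that is, the Gelfand--Kirillov dimension of the module, is $R-{\bf a}(w)$, where ${\bf a}$ is Lusztig's function (\cite{Lu2}; see also \cite{BXX}).

The function ${\bf a}$ is constant on two-sided cells, and so it is also defined on the irreducible characters of $W$. Multiplying a cell by $w_0$ corresponds to tensoring its characters with the sign character, and
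$$
{\bf a}(\chi\otimes{\rm sgn})-{\bf a}(\chi)=\sum_{t}\chi(t)/\chi(1),
$$
where $t$ runs over the $R$ reflections of $W$ (\cite[Chapter 5]{Lu1}, \cite[Chapter 9]{GP}). The simple reflections lie in the cell of the reflection representation, on which ${\bf a}=1$. A reflection has trace $l-2$ in this representation. Therefore
$$
{\bf a}(w_0s)=1+R\,\frac{l-2}{l}=R-(h-1).\qedhere
$$
\end{proof}

\begin{example}
For $F=\Gr(r,N)$ we have $\Delta_F=\{\Lambda\,|\,\Lambda\cap\Lambda_0\neq 0\}$, with $\dim\Lambda_0=N-r$. The support of $\cG_F$ is the conormal variety of $\Delta_F$ \cite{BFL}. Its image consists of the maps $\C^N/\Lambda_0\to\Lambda_0$ of rank at most one, which form a cone of dimension $N-1$.
\end{example}

\subsection{Lagrangian Grassmannians}\label{ssec:lagrangian}
Let $F=\LG(l,2l)$, so that $\fg^*=S^2\C^{2l}$, and $\mu$ is the inclusion on each $T^*_\Lambda F=S^2\Lambda$. Again $\Delta_F=\{\Lambda\,|\,\Lambda\cap\Lambda_0\neq 0\}$, with $\Lambda_0$ Lagrangian. Here a smaller module is available, which comes from the metaplectic representation.

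Let $u$ be an equation of $\Delta_F$ on an open set $V\subset F$. Consider the intersection cohomology Hodge module of the double cover $\{z^2=u\}$, and let $\cN_u$ be the anti-invariant summand of its direct image on $V$. As a $\cD$-module, $\cN_u$ is the unique simple submodule of $\cO_V(*\Delta_F)\,u^{-1/2}$. Write its filtration, starting in degree zero, as $\cF_j\,u^{-1/2}$ with $\cF_j\subset\cO_V(*\Delta_F)$. The double cover has rational singularities, because its Cartier divisor $z=0$ does \cite{El} and it is smooth elsewhere. Hence $\cF_0=\cO_V$, by (H1).

Every unit is locally a square in the analytic topology, so the sheaves $\cF_j$ do not depend on $u$, and they glue over $F$. A vector field $\xi$ acts on them by $g\mapsto\xi(g)-g\,\xi(u)/2u$. Changing $u$ modifies this operator by a regular function. Thus
$$
\cG'_F:=\bigoplus_{j\geq 0}\cF_j/\cF_{j-1}
$$
is a well defined coherent $\Sym T_F$-module. It is equivariant for the stabilizer of $\Lambda_0$.

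\begin{proposition}\label{prop:lagrangian}
The cone $\mu(\Supp\cG'_F)$ has dimension at most $l$.
\end{proposition}

\begin{proof}
The Liouville form vanishes on a conic Lagrangian subvariety. So, if such a subvariety is stable under a group acting on $F$, its covectors are conormal to the orbits. Applying this to the stabilizer of $\Lambda_0$ we get $\mu(\Supp\cG_F')\subset S^2\Lambda_0$.

The variety $F$ is covered by charts of symmetric matrices $x=(x_{ij})$ in which we may take $u=\det x$. For $x$ real and positive definite, $(\det x)^{-1/2}$ is a constant multiple of $\int_{{\mathbb R}^l}\exp(-v^txv)\,dv$. Differentiating under the integral sign, we see that it is killed by the $2\times2$ minors of the matrix $\big((1+\delta_{ij})\,\partial/\partial x_{ij}\big)$. Since $\cN_u\subset\cD\cdot u^{-1/2}$, the covectors in $\Ch(\cN_u)$ have rank at most one. Hence $\mu(\Supp\cG_F')\subset\{v^2\,|\,v\in\Lambda_0\}$.
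\end{proof}

\subsection{The relative version}
We call {\it general case} the case $e=h$ of Theorem \ref{thm:main}, and {\it Lagrangian case} the one in which $F=\LG(l,2l)$ and $e=l+1$.

Let $\pi:Y\to X$ be an $F$-bundle over a smooth projective variety, with a reduction to $B$. In the general case we set $\cG:=\gr\IC_\Delta$, so that $\cG_0=\cO_\Delta(\Delta)$. In the Lagrangian case we define $\cG$ by applying the construction of Section \ref{ssec:lagrangian} to $\Delta\subset Y$, so that $\cG_0=\cO_Y$. In a local trivialization $U\times F$ of the $B$-bundle, $\cG$ is the pullback of $\cG_F$ (respectively $\cG_F'$), with $T_U$ acting as zero.

\begin{proposition}\label{prop:relative}
In both cases, the $\Sym T_Y$-module $\cG=\bigoplus_{j\geq0}\cG_j$ has the following properties.
\begin{enumerate}
\item There are a dense open set $U\subset X$ and $e-1$ vector fields on $\pi^{-1}(U)$ whose common zeros on $\Supp\cG\cap T^*\pi^{-1}(U)$ lie in the zero section.
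\item Let $\sigma$ be a transversal section. Let $N_\sigma$ be $\cO_X$ in the general case, and a square root of $\sigma^*\cO_Y(\Delta)$ in the Lagrangian case. Then $L_i\sigma^*\cG=0$ for $i>0$, and $\sigma^*\cG\otimes N_\sigma$ is the graded $\Sym T_X$-module of a Hodge module on $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Propositions \ref{prop:coxeter} and \ref{prop:lagrangian}, $e-1$ general elements of $\fg$ have no common zero, other than the origin, on the corresponding cone in $\fg^*$. In a local trivialization they give the vector fields required in (1).

In such a trivialization $\sigma$ is the graph of a map $f:U\to F$ transversal to the $B$-orbits. This means that $a:B\times U\to F$, $a(b,x)=bf(x)$, is smooth. For a $B$-equivariant sheaf $\cF$ on $F$ we have $La^*\cF\cong{\rm pr}_U^*Lf^*\cF$, and so $L_if^*\cF=0$ for $i>0$. This gives the first assertion of (2). As in the proof of Proposition \ref{prop:lagrangian}, the covectors of $\Supp\cG$ are conormal to the cells. Hence (H2) applies to $\sigma$, which settles the general case.

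In the Lagrangian case, $N_\sigma$ determines a double cover of $X$ branched along $\sigma^*\Delta$. Let $\cN$ be the anti-invariant summand of the direct image of its intersection cohomology Hodge module. Transversal pullback preserves intersection complexes, so $\cN$ coincides locally with the Hodge module $\sigma^*\cN_u$ provided by (H2). The local sections $(\sigma^*u)^{-1/2}$ glue like local generators of $N_\sigma$. Therefore $\gr\cN=\sigma^*\cG\otimes N_\sigma$.
\end{proof}

\section{Cohomology along sections}\label{sec:estimate}

In this section $X$ is smooth and projective of dimension $n$, and $\Sigma$ is a set of sections of an $F$-bundle $\pi:Y\to X$. We fix ample divisors $H$ on $Y$ and $A$ on $X$, and set
$$
L_\sigma:=\sigma^*H,\qquad |\sigma|:=L_\sigma^{n-1}\cdot A.
$$
We also fix a rational number $\theta\geq 0$ and, for each $\sigma\in\Sigma$, a line bundle $N_\sigma$ numerically equivalent to $\theta(L_\sigma-A)$. The constants implicit in the notation $O(|\sigma|)$ may depend on everything except $\sigma$.

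For small $\epsilon>0$ the divisor $H-\epsilon\pi^*A$ is ample, hence so are all the $L_\sigma-\epsilon A$. It follows that $L_\sigma^j\cdot A^{n-j}=O(|\sigma|)$ for $j<n$. Every subvariety of $X$ is a component of a complete intersection of multiples of $A$, so $L_\sigma^j\cdot\gamma=O(|\sigma|)$ for every fixed $j$-cycle $\gamma$ with $j<n$. By Riemann--Roch, for a fixed integer $t$ and a fixed line bundle $M$,
\begin{equation}\label{eq:RR}
\chi\big(X,\cO_X(tL_\sigma)\otimes N_\sigma\otimes M\big)=\frac{(t+\theta)^n}{n!}\,L_\sigma^n+O(|\sigma|).
\end{equation}

\begin{definition}
An object $\cK$ of the bounded derived category $D^b(Y)$ of coherent sheaves is {\it small in degree $i$} if
$$
\dim\HH^i(X,L\sigma^*\cK\otimes N_\sigma)=O(|\sigma|).
$$
\end{definition}

The next lemma says that this property only depends on what happens over the generic point of $X$.

\begin{lemma}\label{lem:small}
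Let $\cK\in D^b(Y)$.
\begin{enumerate}
\item If $\cK$ is exact over a dense open set of $X$, then it is small in every degree.
\item If $\cV\neq0$ is a vector bundle on $X$, then $\cK$ is small in degree $i$ if and only if $\cK\otimes\pi^*\cV$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose an effective divisor $D\subset X$ such that $\cK$ is exact over $X\setminus D$. The identity of $\cK$ vanishes over $X\setminus D$, so it is killed by a power of the equation of $D$. After replacing $D$ with a multiple, the map $\cK(-\pi^*D)\to\cK$ is therefore zero in $D^b(Y)$. Then $\cK$ is a direct summand of its cone $\cK\otimes^L\pi^*\cO_D$.

The objects $\cK'$ such that $\cK'\otimes^L\pi^*\cO_D$ is small in every degree form a triangulated subcategory, closed under direct summands. It is enough to show that it is the whole $D^b(Y)$. By \cite[Theorem 4]{Or}, any $\dim Y+1$ consecutive powers of a very ample line bundle generate $D^b(Y)$ under shifts, cones and summands. So we need only consider $\cK'=\cO_Y(tH)$ with $t\gg0$. For $t$ large, independently of $\sigma$, Kodaira vanishing applies to the first two terms of
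$$
0\to\cO_X(tL_\sigma-D)\otimes N_\sigma\to\cO_X(tL_\sigma)\otimes N_\sigma\to\cO_D(tL_\sigma)\otimes N_\sigma\to0.
$$
Hence the third term has no higher cohomology, and its $h^0$ is the difference of two Euler characteristics. This difference is $O(|\sigma|)$, by (\ref{eq:RR}).

(2) Let $r=\rk\cV$. For a sufficiently ample divisor $D$, the sheaf $\cO_X(-D)^{\oplus r}$ injects into both $\cV$ and $\cO_X^{\oplus r}$. Pull back these maps to $Y$ and tensor them with $\cK$. Their cones are small in every degree, by (1).
\end{proof}

\begin{proposition}\label{prop:estimate}
Let $\cG=\bigoplus_{j\geq0}\cG_j$ be a coherent graded $\Sym T_Y$-module. Assume that:
\begin{enumerate}
\item for some dense open set $U\subset X$ and some $\delta<n$, there are vector fields $\varphi_1,\dots,\varphi_\delta$ on $\pi^{-1}(U)$ whose common zeros on $\Supp\cG\cap T^*\pi^{-1}(U)$ lie in the zero section;
\item for every $\sigma\in\Sigma$ we have $L_i\sigma^*\cG=0$ for $i>0$, and $\sigma^*\cG\otimes N_\sigma\cong\gr\cN_\sigma$ as graded $\Sym T_X$-modules, for some Hodge module $\cN_\sigma$ on $X$.
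\end{enumerate}
Then $\cG_0$ is small in degree zero.
\end{proposition}

\begin{proof}
Choose an ample effective divisor $D\subset X$ such that the $\varphi_k$ extend to sections of $T_Y(\pi^*D)$. They act on $\cG$ by commuting operators, so for each integer $j$ they define a Koszul complex $\cK_j$ on $Y$, with terms
$$
\cK_j^q=\cG_{j+q}(q\pi^*D)\otimes{\textstyle\bigwedge^q}\C^\delta,\qquad 0\leq q\leq\delta.
$$
These complexes do not depend on $\sigma$. We claim that every $\cK_j$ is small in all degrees $i<n$. This suffices: the only nonzero term of $\cK_{-\delta}$ is $\cG_0(\delta\pi^*D)$, placed in degree $\delta<n$, and we may then apply Lemma \ref{lem:small}(2).

Over $U\setminus D$, the cohomology of $\bigoplus_j\cK_j$ is a coherent graded $\Sym T_Y$-module, which by (1) is supported on the zero section. Hence it has finitely many nonzero graded pieces. So $\cK_j$ is exact over $U\setminus D$ for $j\gg0$, and for these $j$ the claim follows from Lemma \ref{lem:small}(1). We proceed by descending induction on $j$.

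Set $M:=\cO_X(A+\delta D)$. The action of $T_X$ on $\sigma^*\cG$ commutes with that of the $\varphi_k$. We obtain a double complex on $X$ with terms
$$
\Omega^p_X\otimes\sigma^*\cK^q_{j+p}\otimes N_\sigma\otimes M^{-1},\qquad 0\leq p\leq n,\quad 0\leq q\leq\delta.
$$
Let $\cT$ be its total complex. If we filter $\cT$ by $q$, the graded pieces are, by (2), direct sums of copies of
$$
\DR_{j+q}(\cN_\sigma)\otimes\cO_X(-A-(\delta-q)D)\,[-q].
$$
Therefore (H3) gives $\HH^i(X,\cT)=0$ for $i<n$.

Now we filter $\cT$ by $p$. The terms with $p\geq 1$ form a subcomplex, whose quotient is $\sigma^*\cK_j\otimes N_\sigma\otimes M^{-1}$. For $i<n$, the vanishing above shows that $\HH^i$ of the quotient injects into $\HH^{i+1}$ of the subcomplex. Hence
\begin{multline*}
\dim\HH^i(X,\sigma^*\cK_j\otimes N_\sigma\otimes M^{-1})\\
\leq\sum_{p=1}^n\dim\HH^{i+1-p}(X,\Omega_X^p\otimes\sigma^*\cK_{j+p}\otimes N_\sigma\otimes M^{-1}).
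\end{multline*}
By (2), all these pullbacks agree with the derived ones. Since $i+1-p<n$, the right hand side is $O(|\sigma|)$, by induction and Lemma \ref{lem:small}(2). Using that lemma once more, $\cK_j$ is small in degree $i$.
\end{proof}

\section{The inequality and the boundedness theorem}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
An intersection number of nef divisors does not decrease when one factor is replaced by a nef divisor exceeding it by an effective one. So the statement does not depend on the choice of $H$ and $A$. Taking $A$ very ample and cutting with $n-e$ general members of $|A|$, we may assume that $n=e$.

Next we check that it is enough to prove (\ref{eq:main}) for the pullbacks $\sigma'$ of the sections by a generically finite surjective morphism $\nu:X'\to X$ of projective varieties. Let $A'$ be ample on $X'$. The sum $H'$ of the pullbacks of $H$ and $A'$ is ample on $Y\times_XX'$, and $\sigma'^*H'=\nu^*L_\sigma+A'$. The inequality over $X'$ gives
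$$
(\nu^*L_\sigma)^n\leq C\,(\nu^*L_\sigma+A')^{n-1}\cdot A'.
$$
Since $\nu^*A$ is big, $c\,\nu^*A-A'$ is effective for some $c>0$. So the right hand side is at most $C\deg(\nu)\,(L_\sigma+cA)^{n-1}\cdot cA$. This is bounded by a constant times $L_\sigma^{n-1}\cdot A$, because $L_\sigma-\epsilon A$ is ample for some $\epsilon>0$ independent of $\sigma$.

In particular we may assume that $X$ is smooth. Both sides of (\ref{eq:main}) depend only on the numerical class of $L_\sigma$, so it suffices to consider a countable set $\Sigma$ of sections. By Lemma \ref{lem:transversal} we may further assume that the bundle has a reduction to $B$, that every $\sigma\in\Sigma$ is transversal, and that $\sigma^*\cO_Y(\Delta)$ is a square. Choose $A$ so that $H:=\Delta+\pi^*A$ is ample.

The line bundles $N_\sigma$ of Proposition \ref{prop:relative} satisfy $N_\sigma\equiv\theta(L_\sigma-A)$, with $\theta=0$ in the general case and $\theta=1/2$ in the Lagrangian case. By that proposition, $\cG$ satisfies the hypotheses of Proposition \ref{prop:estimate} with $\delta=e-1<n$. Hence $\cG_0$ is small in degree zero.

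In the general case we use the sequence $0\to\cO_Y\to\cO_Y(\Delta)\to\cG_0\to0$. It shows that $\cO_Y(\Delta)$ is small in degree zero, and then so is $\cO_Y(H+\pi^*K_X)$, by Lemma \ref{lem:small}(2). In other words, $h^0(X,K_X+L_\sigma)=O(|\sigma|)$. On the other hand, Kodaira vanishing and (\ref{eq:RR}) give
$$
h^0(X,K_X+L_\sigma)=\frac{L_\sigma^n}{n!}+O(|\sigma|).
$$
Therefore $L_\sigma^n=O(|\sigma|)$, which is (\ref{eq:main}).

In the Lagrangian case $\cG_0=\cO_Y$, so that $h^0(X,\cO_X(K_X+A)\otimes N_\sigma)=O(|\sigma|)$. By Kodaira vanishing and (\ref{eq:RR}) this dimension is $L_\sigma^n/(2^nn!)+O(|\sigma|)$, and we conclude in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Assume first that $P$ is maximal, and write $\sigma^*H\equiv d_\sigma A$. The numbers $d_\sigma$ are positive and lie in a discrete subgroup of ${\mathbb R}$. By (\ref{eq:main}) we have $d_\sigma\leq C$, so the divisors $\sigma^*H$ lie in finitely many numerical classes.

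For arbitrary $P$, the bundle $Y$ embeds in the fiber product of the $G/P'$-bundles, where $P'$ runs over the maximal parabolic subgroups containing $P$. Taking as $H$ a sum of pullbacks of ample divisors on the factors, we reach the same conclusion.

Thus the subvarieties $\sigma(X)\subset Y$ have finitely many Hilbert polynomials. Since the scheme of sections is open in the Hilbert scheme of $Y$, it is of finite type.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vector}]
The Coxeter number of ${\rm PGL}_N$ is $N$. So boundedness follows from Theorem \ref{thm:bounded}, applied to the Grassmann bundles of $\cV$ and of $\cO_X^{\oplus N}$. Conversely, if $\rk\cV>\dim X$ and $t\gg0$, a general section of $\cV(tA)$ vanishes nowhere, so that $\cO_X(-tA)$ is a subbundle of $\cV$. Taking $\cV=\cO_X^{\oplus N}$ and dualizing, we see that $\cO_X(tA)$ is generated by $N$ sections if $N>\dim X$.
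\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:endo}]
By hypothesis there are an ample divisor $A$ and an endomorphism $\psi$ of $X$ with $\psi^*A\equiv qA$, $q>1$. For toric and abelian varieties one may take multiplication by two. We may assume that $n=\dim X\geq e$. Given $f:X\to F$, set $L:=f^*\Delta_F$. Since $\deg\psi=q^n$, the projection formula gives
$$
\big((\psi^t)^*L\big)^j\cdot A^{n-j}=q^{tj}\,L^j\cdot A^{n-j}.
$$
We apply (\ref{eq:main}) to the graphs of the maps $f\circ\psi^t$ in $X\times F$, with $H$ the sum of the pullbacks of $A$ and $\Delta_F$. The left hand side is at least $q^{te}L^e\cdot A^{n-e}$, and the right hand side is $O(q^{t(e-1)})$ as $t\to\infty$. Hence $L^e\cdot A^{n-e}=0$, that is, $\dim f(X)<e$.
\end{proof}

\section{Some remarks on sharpness and on uniform bundles}\label{sec:remarks}

The proof of Corollary \ref{cor:endo} applies to any exponent $e$ for which (\ref{eq:main}) holds. So subvarieties of $F$ with a polarized endomorphism give lower bounds for $e$.

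\begin{example}\label{ex:torus}
The normalization of the closure of a general orbit of a maximal torus in $F$ is a toric variety of dimension $\rk G$. Hence (\ref{eq:main}) fails for every $e\leq\rk G$. This shows that Theorem \ref{thm:main} and Corollary \ref{cor:endo} are optimal for every $\Gr(r,N)$, where $e=N$, and for every $\LG(l,2l)$, where $e=l+1$.
\end{example}

\begin{example}\label{ex:quadric}
For the other groups one cannot replace $h$ by $\rk G+1$ in general. For $k\geq2$, the equations $x_iy_i+z_iw_i=0$, $i=1,\dots,k$, define a subvariety of dimension $3k-1$ of a smooth quadric of dimension $4k-2$. Raising the coordinates to the third power is a polarized endomorphism of it. So this quadric, for which $\rk G=2k$ and $h=4k-2$, requires $e\geq3k$.
\end{example}

\begin{remark}\label{rem:frobenius}
Suppose that $\dim F\geq h$. In positive characteristic, the powers of the Frobenius endomorphism of $F$ violate Theorem \ref{thm:bounded}. Over $\C$, multiplication by $d^i$ on $H^{2i}(F,{\mathbb Z})$ is a ring endomorphism preserving the effective classes, for every positive integer $d$. So the theorem cannot be obtained from the ring structure and the effective cones alone.
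\end{remark}

Finally we return to uniform flag bundles, for which we use the terminology of \cite[Section 2]{MOS}. Let $\cM$ be an unsplit dominating family of rational curves on a Fano manifold $X$, with universal family $\cU\to\cM$ and evaluation $q:\cU\to X$. Set $\cM_x:=q^{-1}(x)$. The splitting theorem of \cite{MOS} compares $h$ with the effective good divisibility of $\cM_x$. Comparing $h$ with its dimension gives a finiteness statement.

\begin{corollary}\label{cor:uniform}
Assume that $b_2(X)=b_4(X)=1$, and that some $\cM_x$ contains a projective variety $V$ of Picard number one with $\dim V\geq h$. Then the $G/B$-bundles over $X$ that are uniform with respect to $\cM$, with a given tag, form a bounded family.
\end{corollary}

\begin{proof}
Let $\cV=E\times^G\fg$ be the adjoint bundle of one of them. Its splitting type on the curves of $\cM$ is determined by the tag; say that it consists of the integers $a_i$, with multiplicities $r_i$. The relative Harder--Narasimhan filtration of $q^*\cV$ comes from a reduction of $q^*E$ to a parabolic subgroup $P$, which depends only on the tag \cite[Section 2.6]{MOS}. Over $V$ this reduction is a morphism $V\to G/P$, and the graded pieces of the filtration are pullbacks of fixed homogeneous bundles. Let $\Gamma$ be the normalization of a fixed curve in $V$. By Theorem \ref{thm:bounded}, the degrees $d_i$ of the graded pieces on $\Gamma$ take finitely many values.

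The ruled surface $S=\Gamma\times_\cM\cU$ maps onto a surface in $X$, contracting a section to $x$. Let $\lambda$ be the pullback to $S$ of an ample class, normalized to have degree one on a fiber $\phi$. The $i$-th graded piece has Chern character $(r_i+d_i\phi)\exp(a_i\lambda)$ on $S$. Since $c_1(\cV)=0$, we get
$$
-c_2(\cV)\cdot q_*[S]=\sum_i\Big(a_id_i+\frac{r_ia_i^2}{2}\,\lambda^2\Big).
$$
As $b_4(X)=1$, the class $c_2(\cV)$ takes finitely many values. Restricting to a general curve of $\cM$, we see that the slopes of the subsheaves of $\cV$ are bounded above in terms of the $a_i$. By Maruyama's theorem \cite{Mar}, reflexive sheaves with given rank, $c_1$ and $c_2$, and with such a bound on slopes, form a bounded family. The Lie brackets on the members of a bounded family of vector bundles are parametrized by a scheme of finite type, and the flag bundle is recovered as the bundle of Borel subalgebras of $\cV$.
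\end{proof}

For instance, on the spinor variety of type ${\rm D}_m$, $m\geq 4$, we have $\cM_x=\Gr(2,m)$. Uniform flag bundles of classical type on it are diagonalizable for $h<m$ \cite{MOS}, and the universal bundle shows that this fails for $h=m$. By Corollary \ref{cor:uniform}, those with a given tag remain bounded up to $h=2m-4$, for every $G$.

Examples \ref{ex:torus} and \ref{ex:quadric} leave the following question open.

\begin{problem}
For the remaining rational homogeneous manifolds of Picard number one, determine the smallest exponent $e$ for which (\ref{eq:main}) always holds. It satisfies $\rk G+1\leq e\leq h$.
\end{problem}

\end{document}
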